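\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\geom}{{\operatorname{geom}}}
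\newcommand{\by}[1]{\overset{#1}{\longrightarrow}}
\newcommand{\iso}{\by{\sim}}
\newcommand{\inj}{\hookrightarrow}
\newcommand{\jni}{\hookleftarrow}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{qns}[thm]{Questions}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Semisimplicity of Frobenius in rank two]{Semisimplicity of Frobenius for local systems of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Frobenius acts semisimply on every closed fibre of an irreducible lisse $\ell$-adic sheaf of rank $2$ on a normal variety over a finite field. This was known for sheaves which occur in a family of abelian varieties; whether they all do, up to a twist, is open already on projective curves. The theorem extends to semisimple sheaves of any rank whose monodromy group has only simple factors of type $A_1$. It implies that local-global compatibility for $\GL_2$ over a function field holds without Frobenius semisimplification. The proof turns the nilpotent part of Frobenius into a numerically trivial divisor on a surface of shtukas.
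\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a normal connected variety over a finite field, and let $\sE$ be an irreducible lisse $\bar\Q_\ell$-sheaf on $X$. Each closed point $x$ of $X$ provides a Frobenius automorphism $\Fr_x$ of the stalk $\sE_{\bar x}$. Its characteristic polynomial is well understood since the work of Drinfeld and L.~Lafforgue \cite{LL}: after a twist of $\sE$, its roots are Weil numbers, and when $X$ is a curve it is the Hecke polynomial of a cusp form. Its Jordan form is another matter. One expects that
\begin{equation}\label{SS}\tag{SS}
\text{$\Fr_x$ acts semisimply on $\sE_{\bar x}$, for every closed point $x$.}
\end{equation}
This is the counterpart for local systems of the semisimplicity conjecture of Grothendieck and Serre on the cohomology of smooth projective varieties, for which we refer to \cite{tate}. Deligne's semisimplicity theorem \cite[3.4.1 (iii)]{WeilII} does not touch it, as it concerns the \emph{geometric} fundamental group. Nor does the trace formula, which does not see nilpotent endomorphisms: this is why the global Langlands correspondence is compared with the local one only after Frobenius semisimplification \cite[Cor.~VII.5]{LL}.

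The problem begins in rank $2$, at the points where $\Fr_x$ has a double eigenvalue. Such points do exist: think of supersingular elliptic curves. Here is what was known. If $X$ is a curve and the automorphic representation attached to $\sE$ has a square integrable local component, then Drinfeld's theory of elliptic modules \cite{ellmod} finds a twist of $\sE$ in the Tate module of an abelian variety over the function field, and \eqref{SS} follows from Weil's theorem for abelian varieties. Krishnamoorthy and P\'al have extended this to bases of higher dimension under hypotheses which include infinite monodromy at infinity \cite{KP2}. They conjecture that an abelian scheme exists whenever the geometric monodromy is infinite and the determinant is cyclotomic \cite{KP1}. But this conjecture is open already for a projective curve of genus $\ge 2$, where there are many such sheaves \cite{count}; to our knowledge, so was \eqref{SS}.

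In this article we prove \eqref{SS} in rank $2$, without constructing any abelian scheme. More precisely, we obtain the following.
\begin{description}
\item[Rank two] \eqref{SS} holds for every irreducible $\sE$ of rank $2$, with no condition on $X$ beyond normality, on the ramification or on the point (Theorem \ref{t4.1}).
\item[Type $A_1$] \eqref{SS} holds for a semisimple $\sE$ of any rank if all simple factors of its monodromy group are of type $A_1$ (Theorem \ref{t4.2}). This covers orthogonal sheaves of rank $3$ and $4$.
\item[Pull-backs] Such a sheaf remains semisimple, as a representation of the arithmetic fundamental group, after pull-back to any normal connected variety (Corollary \ref{c5.1}).
\item[Bad places] All Weil--Deligne representations of an irreducible two-dimensional representation of a global function field are Frobenius semisimple (Corollary \ref{c5.2}).
\item[Abelian fibres] The conjecture of Krishnamoorthy and P\'al is true fibre by fibre (Corollary \ref{c5.3}).
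\end{description}
We do not prove \eqref{SS} for other monodromy groups. Remark \ref{r3.1} explains where the argument stops.

\subsection*{Strategy} We replace a question on $\ell$-adic matrices by a question on algebraic cycles. Suppose that $X$ is a curve, that $x$ is rational, and let $g$ be the action of $\Fr_x$ on $V=\sE_{\bar x}$. The shtukas of rank $2$ whose two legs both lie at $x$ form a surface. Its $H^2_c$ contains a copy of $\End(V)$, on which Frobenius acts by conjugation by $g$, and the first partial Frobenius by left multiplication by $g$ (Proposition \ref{p3.1}). The identity of $V$ is the class of a divisor, and the partial Frobenius preserves such classes (Proposition \ref{p2.1}). Hence $g$ is the class of a divisor, and so is its nilpotent part $n$. On the other hand $n$ has the form $gug^{-1}-u$, which forces this divisor to be numerically trivial. So $n=0$.

Several ingredients of this argument have a history. Testing semisimplicity on $\End(V)$ at the eigenvalue $1$, and relating it to the equality of numerical and homological equivalence, is classical: see Milne \cite[\S 8]{milne} and Tate \cite[\S 2]{tate}. The class of the identity is a creation operator of V.~Lafforgue, who composes it with a partial Frobenius in order to recover the Hecke operators \cite[\S 6]{VL}. Proposition \ref{p3.1} is close to a special case of results of Lafforgue and Zhu \cite{LZ}; we give a direct proof, which depends on Xue's smoothness theorem \cite{xue2}. Finally, our divisors are analogues of the Goren--Oort cycles by which Tian--Xiao \cite{TX} and Xiao--Zhu \cite{XZ} prove cases of the Tate conjecture. They do so for sufficiently general Satake parameters, whereas we are concerned with the degenerate ones.

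\subsection*{Conventions and notation} We write $k=\F_q$ and $\Lambda=\bar\Q_\ell$, where $\ell\nmid q$, and we fix a square root of $q$ in $\Lambda$. A variety is a separated $k$-scheme of finite type, and a bar denotes extension of scalars to an algebraic closure $\bar k$. A lisse sheaf on a connected variety $X$ is a continuous finite-dimensional $\Lambda$-linear representation of $\pi_1(X)$. The words \emph{irreducible} and \emph{semisimple} refer to this group, not to its geometric part, and the \emph{monodromy group} is the Zariski closure of its image. Frobenius elements are geometric. We use freely that a semisimple representation stays semisimple on a subgroup of finite index, and that an automorphism of a finite-dimensional $\Lambda$-vector space is semisimple as soon as one of its positive powers is.

\numberwithin{equation}{section}

\section{Two lemmas}\label{s1}

\subsection{Complete curves on open surfaces} We shall meet surfaces which are neither schemes nor of finite type.

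\begin{defn}\label{d1.1} A \emph{stacky surface} is a $k$-stack $Y$ which is an increasing union of open substacks $Y_i=[T_i/\Gamma_i]$, where $T_i$ is a smooth quasi-projective $k$-variety of pure dimension $2$ and $\Gamma_i$ is a finite group. We set
\[H(Y)=\varinjlim_i H^2_c(\bar Y_i,\Lambda(1))\]
and write $F$ for the Frobenius automorphism of this space. We write $A(Y)\subseteq H(Y)$ for the sum of the images of the maps
\[H^2_Z(\bar Y,\Lambda(1))\to H(Y),\]
where $Z$ runs through the closed substacks of $\bar Y$ of dimension $\le 1$ which are proper over $\bar k$.
\end{defn}

If $Y$ is a variety, $A(Y)$ is the $\Lambda$-span of the classes of complete curves, by cohomological purity.

\begin{lemma}\label{l1.1} Let $Y$ be a stacky surface, and let $y\in A(Y)$ and $z\in H(Y)$ be such that
\[Fy=y,\qquad Fz-z=y.\]
Then $y=0$.
\end{lemma}

\begin{proof} For $i$ large, $\bar Y_i$ contains a support of $y$, the class $z$ comes from $H(Y_i)$ and both relations hold there. Since $H(Y_i)=H(T_i)^{\Gamma_i}$ and $T_i\to Y_i$ is finite, we may assume that $Y$ is a smooth quasi-projective surface. Choose a smooth projective compactification $P$ of $Y$ over $k$, with boundary $D$. We have an exact sequence of Frobenius modules
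\begin{equation}\label{eq1.1}
H^1(\bar D,\Lambda(1))\to H(Y)\by{j} H^2(\bar P,\Lambda(1)).
\end{equation}

The intersection form on $\NS(\bar P)\otimes\Q$ is nondegenerate, because a numerically trivial divisor has a nonzero multiple which is algebraically trivial \cite{matsusaka}. Hence $L=\NS(\bar P)\otimes \Lambda$ embeds in $H^2(\bar P,\Lambda(1))$, and the cup-product pairing is nondegenerate on $L$. By hypothesis, $j(y)\in L$.

Choose $m\ge 1$ such that $F^m$ is the identity on $L$. Our two relations give $F^mz-z=my$. As the pairing is $F$-invariant, we get for any $d\in L$
\[m\langle j(y),d\rangle=\langle F^mj(z),d\rangle-\langle j(z),d\rangle=\langle j(z),F^{-m}d\rangle-\langle j(z),d\rangle=0.\]
Therefore $j(y)=0$. But $D$ is proper of dimension $\le 1$, so the eigenvalues of Frobenius on the left term of \eqref{eq1.1} have weight $-1$ or $-2$. Thus $F$ has no nonzero fixed vector in the kernel of $j$, and $y=0$.
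\end{proof}

\subsection{A theorem of Boston, Lenstra and Ribet} Let $W$ be a group, and let $\sigma:W\to \GL(V)$ be an irreducible representation of dimension $2$ over $\Lambda$. By \cite[Th.~1]{BLR}, the kernel of the surjection $\Lambda[W]\to \End(V)$ is generated as a two-sided ideal by the elements
\begin{equation}\label{eq1.2}
\gamma^2-\tr\sigma(\gamma)\,\gamma+\det\sigma(\gamma),\qquad \gamma\in W.
\end{equation}

\begin{lemma}\label{l1.2} Let $M$ be a $\Lambda$-linear representation of $W\times W$, and let $m\in M$ be a nonzero vector fixed by the diagonal. Suppose that the elements \eqref{eq1.2}, acting through the first factor, annihilate $M$. Then there is an injective linear map $\theta:\End(V)\to M$ such that $\theta(1)=m$ and
\[(\gamma_1,\gamma_2)\,\theta(u)=\theta\big(\sigma(\gamma_1)\,u\,\sigma(\gamma_2)^{-1}\big)\]
for all $\gamma_1,\gamma_2\in W$ and $u\in \End(V)$.
\end{lemma}

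\begin{proof} By the theorem just quoted, the action of $\Lambda[W]$ through the first factor comes from an action of $\End(V)$. Set $\theta(u)=um$. It suffices to check the formula for $u=\sigma(\gamma)$, when it follows from
\[(\gamma_1,\gamma_2)(\gamma,1)m=(\gamma_1\gamma\gamma_2^{-1},1)(\gamma_2,\gamma_2)m=(\gamma_1\gamma\gamma_2^{-1},1)m.\]
The formula shows that the kernel of $\theta$ is a two-sided ideal of $\End(V)$. It does not contain $1$, so it is zero.
\end{proof}

\section{Shtukas with two legs}\label{s2}

The first two subsections recall known results. We follow \cite{VL}, where they are proven for any split reductive group. Our case is that of $\GL_2$, of the set of legs $\{1,2\}$ and of the representation $\St\boxtimes\St^\vee$, where $\St$ is the standard representation of the dual group.

\subsection{Three stacks}\label{s2.A} Let $C$ be a smooth projective geometrically connected curve over $k$, with function field $K$ and ring of ad\`eles $\A$. Let $N\subset C$ be a finite subscheme and $U=C-N$. Fix an id\`ele $a$ of positive degree. Below, a \emph{bundle} is a vector bundle of rank $2$ with a trivialisation along $N$, maps of bundles respect the trivialisations, and all moduli stacks are divided by the action of $a^\Z$. The bundles on $C$ itself thus form a discrete stack $\Sigma$, whose set of points is
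\[\GL_2(K)\backslash \GL_2(\A)/K_N\,a^\Z\]
for $K_N$ the principal congruence subgroup of level $N$. We write $\sA$ for the space of $\Lambda$-valued functions with finite support on this set. It contains the cusp forms.

If $T$ is a $k$-scheme and $\sV$ is a bundle on $C\times T$, set ${}^\tau\sV=(1\times\Frob_T)^*\sV$. Let $\sY$ and $\sY'$ be the stacks over $U\times U$ whose objects over $(x_1,x_2)\in U(T)^2$ are, respectively, the diagrams of bundles
\[\sV\overset{x_1}{\inj}\sV'\overset{x_2}{\jni}{}^\tau\sV\qquad\text{and}\qquad \sV\overset{x_2}{\jni}\sV''\overset{x_1}{\inj}{}^\tau\sV.\]
Here the label $x_i$ means that the cokernel is an invertible sheaf on the graph of $x_i$. Forgetting the middle term defines proper surjective morphisms
\[\sY\by{\beta}\sS\overset{\beta'}{\longleftarrow}\sY'\]
onto a stack $\sS$ of modifications $\sV\dashrightarrow{}^\tau\sV$. The three stacks are separated, and $\sY,\sY'$ are smooth of relative dimension $2$ over $U\times U$. They are exhausted by the open substacks where the Harder--Narasimhan polygon of $\sV$ is bounded, and each of these becomes a quasi-projective scheme when the level is large enough (\cite{Fsheaves}, \cite[Prop.~2.16]{var}, \cite[\S 2]{VL}). In particular, the fibres of $\sY$ and $\sY'$ at a rational point of $U\times U$ are stacky surfaces.

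Let $\Frob_1=\Frob\times 1$ and $\Frob_2=1\times\Frob$ be the partial Frobenius endomorphisms of $U\times U$. The rule
\[(\sV\inj\sV'\jni{}^\tau\sV)\longmapsto(\sV'\jni{}^\tau\sV\inj{}^\tau\sV')\]
defines a morphism $\varphi_1:\sY\to\sY'$ over $\Frob_1$, and one defines $\varphi_2:\sY'\to\sY$ over $\Frob_2$ in the same way. Their two compositions are the Frobenius endomorphisms, and they are finite universal homeomorphisms \cite[\S 3]{VL}.

\subsection{Their cohomology}\label{s2.B} The geometric Satake equivalence provides a complex $\sF$ on $\sS$, together with isomorphisms
\begin{equation}\label{eq2.1}
R\beta_*\Lambda(1)[2]\simeq \sF\simeq R\beta'_*\Lambda(1)[2].
\end{equation}
Let $\sH$ be the $0$-th direct image with compact supports of $\sF$ on $U\times U$, defined as the colimit over the Harder--Narasimhan truncations. By \eqref{eq2.1}, it is also the second direct image with compact supports of $\Lambda(1)$, from either $\sY$ or $\sY'$. Let $\Delta:U\to U\times U$ be the diagonal.

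\begin{thm}[V.~Lafforgue]\label{t2.1} a) Pull-back by $\varphi_1$ and $\varphi_2$, normalised by constant factors, defines commuting isomorphisms $F_i:\Frob_i^*\sH\iso\sH$. Their composition is the canonical isomorphism $\Frob^*\sH\iso\sH$.\\
b) Over the diagonal, the closed substack of $\sS$ where the modification is an isomorphism is $\Sigma\times U$, and its constant sheaf is a direct summand of the restriction of $\sF$. This yields an injective map
\[c:\sA\to H^0(U,\Delta^*\sH).\]
c) For each closed point $v$ of $U$, the spherical Hecke algebra at $v$ acts on $\sH$, compatibly with $F_1$, $F_2$ and $c$. Let $t_v$ and $d_v$ be its elements corresponding to $\St$ and $\det\St$ under the Satake isomorphism. Then, on $\{v\}\times U$,
\begin{equation}\label{eq2.2}
(F_1^{\deg v})^2-t_v\,F_1^{\deg v}+d_v=0.
\end{equation}
\end{thm}

See \cite[\S 4]{VL} for a). In b), the summand comes from the trivial summand of $\St\otimes\St^\vee$, and $c$ is the creation morphism of \cite[\S 5]{VL}. For c), see \cite[Prop.~6.2 and 7.1]{VL}.

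\begin{thm}[Xue \cite{xue2}]\label{t2.2} The sheaf $\sH$ is a filtered colimit of lisse sheaves on $U\times U$.
\end{thm}

Thus we may view $\sH$ as a representation of $\pi_1(U\times U)$ which is a union of continuous finite-dimensional ones. It is essential for us that no point of $U\times U$ is removed here.

From now on we fix a rational point $x\in U(k)$, and write $W\subset\pi_1(U,\bar x)$ for the Weil group. We need Drinfeld's lemma \cite{icm} in its version with rational coefficients \cite[\S 3]{xue1}:

\begin{thm}[Drinfeld]\label{t2.3} Let $\sM$ be a lisse sheaf on $U\times U$, with isomorphisms $F_1,F_2$ which commute and whose composition is the canonical one. Then the stalk of $\sM$ at $(\bar x,\bar x)$ carries a continuous action of $W\times W$ with the following properties. The diagonal acts by the monodromy of $\Delta^*\sM$. The first factor acts by the monodromy of the Weil sheaf on $U$ given by the restriction of $\sM$ to $\bar U\times\{\bar x\}$ and by $F_1$.
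\end{thm}

In particular $(\Fr_x,1)$ acts as $F_1$. More generally, for any closed point $v$, the action of $(\Fr_v,1)$ is conjugate to that of $F_1^{\deg v}$ on the stalk at $(\bar v,\bar x)$.

\subsection{When the legs meet}\label{s2.C} Let $Y$, $Y'$ and $S$ be the fibres of $\sY$, $\sY'$ and $\sS$ at $(x,x)$. The stalk of $\sH$ at $(\bar x,\bar x)$ is $H(Y)$. Since $x$ is rational, $F_1$ and $F_2$ induce automorphisms of this space, with product $F$. For $f\in\sA$, write $c_x(f)\in H(Y)$ for the value of $c(f)$ at $\bar x$. The map $c_x$ is injective, as it is induced by the inclusion of a direct summand.

\begin{prop}\label{p2.1} The subspace $A(Y)$ contains $c_x(\sA)$ and is stable under $F_1$.
\end{prop}

\begin{proof} We first describe the fibres of $\beta:Y\to S$ and $\beta':Y'\to S$. At a geometric point of $S$, view $\sV$ and ${}^\tau\sV$ as subsheaves of their common generic fibre. If they are distinct, the middle term of the diagram is determined by
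\[\sV'=\sV+{}^\tau\sV,\qquad \sV''=\sV\cap{}^\tau\sV.\]
If they are equal, the point belongs to the discrete substack $\Sigma$, and the middle term varies in a projective line.

Call a closed substack of $\bar Y$, $\bar Y'$ or $\bar S$ \emph{small} if it is proper over $\bar k$ and of dimension $\le 1$. A small substack of $\bar S$ contains only finitely many points of $\Sigma$. As $\beta$ and $\beta'$ are proper, the above shows that images and inverse images of small substacks under these maps are small.

For $Z\subset\bar S$ small, \eqref{eq2.1} and proper base change give a commutative diagram
\[\begin{CD}
H^2_{\beta^{-1}Z}(\bar Y,\Lambda(1))@>\sim>> H^0_Z(\bar S,\sF)@>\sim>> H^2_{\beta'^{-1}Z}(\bar Y',\Lambda(1))\\
@VVV @VVV @VVV\\
H(Y)@>\sim>> H^0_c(\bar S,\sF)@>\sim>> H(Y').
\end{CD}\]
Every small substack of $\bar Y$ lies in some $\beta^{-1}Z$, and likewise for $\bar Y'$. Hence $A(Y)$ and $A(Y')$ both correspond to the sum of the images of the middle vertical maps. In particular, the bottom composition $\iota$ carries $A(Y)$ onto $A(Y')$.

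By Theorem \ref{t2.1} b), $c_x(f)$ is the image of $f$ under a morphism $\Lambda_\Sigma\to\sF|_S$. So it comes from $H^0_Z(\bar S,\sF)$, where $Z\subset\Sigma$ is the finite support of $f$. This proves the first claim.

For the second, $\varphi_1$ restricts to a $k$-morphism $Y\to Y'$ which is a finite universal homeomorphism. Inverse images of small substacks are therefore small, and $\varphi_1^*A(Y')\subseteq A(Y)$. But $F_1$ is a scalar multiple of $\varphi_1^*\circ\iota$.
\end{proof}

\section{The case of a curve}\label{s3}

\subsection{Endomorphisms as cohomology classes} Let $C$ be as in \S\ref{s2.A}, let $U\subseteq C$ be an open subset with a rational point $x$, and let
\[\sigma:\pi_1(U,\bar x)\to\GL(V)\]
be an irreducible lisse sheaf of rank $2$ whose determinant has finite order. The Langlands correspondence (\cite{icm}, \cite[Th.~VI.9]{LL}) attaches to $\sigma$ a cuspidal automorphic representation of $\GL_2(\A)$, unramified on $U$ and with central character of finite order. Hence we may choose $N$ with support $C-U$, the id\`ele $a$, and a nonzero cusp form $f\in\sA$ in such a way that
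\begin{equation}\label{eq3.1}
t_vf=\tr\sigma(\Fr_v)\,f,\qquad d_vf=\det\sigma(\Fr_v)\,f
\end{equation}
for all closed points $v$ of $U$. (A change of sign conventions would only replace the automorphic representation by its contragredient.) Keep the notation of \S\ref{s2.C}, and set $g=\sigma(\Fr_x)$.

\begin{prop}\label{p3.1} There is an injective linear map $\theta:\End(V)\to H(Y)$ such that, for all $u\in\End(V)$,
\[\theta(1)=c_x(f),\qquad F_1\theta(u)=\theta(gu),\qquad F\theta(u)=\theta(gug^{-1}).\]
\end{prop}

\begin{proof} Let $\sH_f\subseteq\sH$ be the subsheaf on which all the $t_v$ and $d_v$ act by the scalars of \eqref{eq3.1}. It is stable under $F_1$ and $F_2$, and its stalk contains $c_x(f)$. By Theorem \ref{t2.2}, there is a lisse subsheaf $\sM_0\subseteq \sH_f$ whose stalk $M_0$ contains $c_x(f)$. Consider
\[\sM=\sum_{i\ge 0}F_1^i\big((\Frob_1^i)^*\sM_0\big)\subseteq\sH_f.\]
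This is a sum of lisse subsheaves. Its stalk at $(\bar x,\bar x)$ is $M=\sum_i F_1^iM_0$, which equals $M_0+F_1M_0$ by \eqref{eq2.2} for $v=x$. So $M$ is finite-dimensional and $\sM$ is lisse. The injection $F_1:\Frob_1^*\sM\to\sM$ is bijective for reasons of rank. Since the canonical Frobenius isomorphism respects every subsheaf, $F_2$ also induces an isomorphism $\Frob_2^*\sM\iso\sM$.

Theorem \ref{t2.3} now gives an action of $W\times W$ on $M$, in which $(\Fr_x,1)$ acts as $F_1$ and $(\Fr_x,\Fr_x)$ acts as $F$. The vector $c_x(f)$ is nonzero. It is fixed by the diagonal, being the value of a global section of $\Delta^*\sH$.

Let $r$ be the action of the first factor. By \eqref{eq2.2} and the definition of $\sH_f$, the identity
\begin{equation}\label{eq3.2}
r(\gamma)^2-\tr\sigma(\gamma)\,r(\gamma)+\det\sigma(\gamma)=0
\end{equation}
holds whenever $\gamma$ is a Frobenius element at a closed point of $U$. Taking $\gamma=\Fr_x$, we see that the eigenvalues of $r(\Fr_x)$ are eigenvalues of $g$, hence are $\ell$-adic units. So $i\mapsto r(\Fr_x)^i$ extends continuously from $\Z$ to $\hat\Z$. As
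\[W=\pi_1(\bar U,\bar x)\rtimes\Fr_x^{\Z},\qquad \pi_1(U,\bar x)=\pi_1(\bar U,\bar x)\rtimes\Fr_x^{\hat\Z},\]
it follows that $r$ extends to a continuous representation of $\pi_1(U,\bar x)$. By Chebotarev's density theorem, \eqref{eq3.2} then holds for every $\gamma$. We conclude by Lemma \ref{l1.2}.
\end{proof}

\subsection{Semisimplicity}

\begin{thm}\label{t3.1} Let $U$ be a smooth connected curve over $k$, and let $\sE$ be a semisimple lisse sheaf of rank $2$ on $U$. Then $\Fr_x$ acts semisimply on $\sE_{\bar x}$ for every closed point $x$ of $U$.
\end{thm}

\begin{proof} Replacing $k$ by the residue field of $x$, and $U$ by a connected component of its base change, we may assume that $x$ is rational. Then $U$ is geometrically connected, and $\sE$ is still semisimple. If $\sE$ is a sum of two sheaves of rank $1$ there is nothing to prove, so suppose it irreducible. By \cite[1.3.4]{WeilII}, a twist by a character of $\Gal(\bar k/k)$ makes its determinant of finite order; this multiplies $\Fr_x$ by a scalar. We are now in the situation of Proposition \ref{p3.1}.

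Suppose that $g$ is not semisimple. In a suitable basis of $V$, we have $g=\alpha(1+n)$ with $\alpha\in\Lambda^*$ and $n=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. If $u=\left(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right)$, then
\[gng^{-1}=n,\qquad gug^{-1}-u=n.\]
Hence $y=\theta(n)$ and $z=\theta(u)$ satisfy $Fy=y$ and $Fz-z=y$. Moreover
\[y=\theta(\alpha^{-1}g-1)=\alpha^{-1}F_1c_x(f)-c_x(f)\]
belongs to $A(Y)$, by Proposition \ref{p2.1}. Lemma \ref{l1.1} gives $y=0$, which contradicts the injectivity of $\theta$.
\end{proof}

\begin{rk}\label{r3.1} For $\GL_r$, the stack corresponding to $Y$ has dimension $2r-2$, and the projective lines of \S\ref{s2.C} are replaced by copies of $\P^{r-1}$. The analogue of Lemma \ref{l1.1} would require numerically trivial cycles of codimension $r-1$ to be homologically trivial. This is not known for $r\ge 3$.
\end{rk}

\section{Higher dimension and higher rank}\label{s4}

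In this section, $X$ is a normal connected variety and $x$ is a closed point of $X$.

\subsection{Reduction to curves}

\begin{thm}\label{t4.1} If $\sE$ is a semisimple lisse sheaf of rank $2$ on $X$, then $\Fr_x$ acts semisimply on $\sE_{\bar x}$.
\end{thm}

\begin{proof} By \cite[Th.~4.1]{dJ}, there is a proper, surjective and generically finite morphism $X'\to X$ with $X'$ smooth and connected. As $X$ is normal, the image of $\pi_1(X')$ in $\pi_1(X)$ has finite index, so the pull-back of $\sE$ is semisimple. The Frobenius at a point above $x$ acts as a power of $\Fr_x$. We may thus assume that $X$ is smooth, and also that $\sE$ is irreducible. In this case, by \cite[Prop.~B.1]{EK}, there is a morphism from a smooth connected curve to $X$ whose image contains $x$ and such that the pull-back of $\sE$ is irreducible. Apply Theorem \ref{t3.1} to it.
\end{proof}

\subsection{Sheaves of type $A_1$}

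\begin{defn} A lisse sheaf is \emph{of type $A_1$} if it is semisimple and if the adjoint group of the identity component of its monodromy group is a product, possibly empty, of copies of $\PGL_2$.
\end{defn}

\begin{ex} A semisimple sheaf of rank $\le 4$ which has a nondegenerate symmetric bilinear form with values in a sheaf of rank $1$ is of type $A_1$. Indeed, the derived Lie algebra of its monodromy group embeds in $\mathfrak{so}_4=\mathfrak{sl}_2\times\mathfrak{sl}_2$.
\end{ex}

\begin{thm}\label{t4.2} Let $\rho:\pi_1(X,\bar x)\to\GL(V)$ be a lisse sheaf with monodromy group $G$, and let $u_x\in G^0(\Lambda)$ be the unipotent part of $\rho(\Fr_x)$.\\
a) We have $h(u_x)=1$ for every surjective homomorphism $h:G^0\to\PGL_2$.\\
b) If $\rho$ is of type $A_1$, then $\rho(\Fr_x)$ is semisimple.
\end{thm}

\begin{proof} a) We may replace $(X,\bar x)$ by a pointed connected finite \'etale covering: this does not change $G^0$, and replaces $u_x$ by a positive power. So we may assume that $G=G^0$. Then $h\circ\rho$ takes values in $\PGL_2(E)$ for some finite extension $E$ of $\Q_\ell$. The map $\SL_2(E)\to\PGL_2(E)$ is a local isomorphism of $\ell$-adic Lie groups, hence has a continuous homomorphic section over an open subgroup. After passing to a further covering, $h\circ\rho$ therefore lifts to a lisse sheaf $\sigma$ of rank $2$. This sheaf is irreducible, because the image of $h\circ\rho$ is Zariski dense in $\PGL_2$. By Theorem \ref{t4.1}, $\sigma(\Fr_x)$ is semisimple. So is its image $h(\rho(\Fr_x))$, whose unipotent part is $h(u_x)$.

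b) Here $G^0$ is reductive, and a) shows that $u_x$ is central in $G^0$. The centre of a connected reductive group has no nontrivial unipotent element.
\end{proof}

\section{Three consequences}\label{s5}

\subsection{Pull-backs} The following deduction from Deligne's theorem is in the manner of Fu \cite{fu}.

\begin{cor}\label{c5.1} Let $\psi:X'\to X$ be any morphism of normal connected varieties. If $\sE$ is a sheaf of type $A_1$ on $X$, then $\psi^*\sE$ is semisimple.
\end{cor}

\begin{proof} The irreducible summands of $\sE$ are of type $A_1$, so we may assume $\sE$ irreducible and, after a twist, with determinant of finite order. Then $\sE$ is pure (\cite[Prop.~VII.7]{LL}, completed in \cite{finitude}), and so is $\psi^*\sE$. Let $G$ be the monodromy group of $\psi^*\sE$, and let $G_\geom\subseteq G$ be its geometric monodromy group. By \cite[3.4.1 (iii)]{WeilII}, $G_\geom$ is reductive.

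Let $y$ be a closed point of $X'$. The powers of $\Fr_y$ are Zariski dense in a subgroup of finite index of $G/G_\geom$, and they are semisimple by Theorem \ref{t4.2} b) applied to $\psi(y)$. Hence the identity component of $G/G_\geom$ is a torus, and $G$ is reductive.
\end{proof}

\subsection{Bad places}

\begin{cor}\label{c5.2} Let $K$ be the function field of a curve over $k$, and let $\rho:\Gal(K^s/K)\to\GL_2(\Lambda)$ be continuous, irreducible and unramified at almost all places. At every place $v$ of $K$, the Weil--Deligne representation $(r,\mathsf{N})$ of $\rho$ is Frobenius semisimple.
\end{cor}

\begin{proof} As $r$ has finite image on inertia, it suffices to find one element $w$ of nonzero degree in the Weil group of $K_v$ such that $r(w)$ is semisimple. If $\mathsf{N}\ne 0$, conjugation by $r(w)$ multiplies $\mathsf{N}$ by a nontrivial power of $q$, for any such $w$. So the two eigenvalues of $r(w)$ are distinct.

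If $\mathsf{N}=0$, then $r$ is the restriction of $\rho$, and $\rho$ becomes unramified over a finite separable extension of $K_v$. By Krasner's lemma, this extension is the completion of a finite separable extension $K'/K$ at some place $v'$. The restriction of $\rho$ to $K'$ is a semisimple lisse sheaf on a smooth curve containing $v'$. By Theorem \ref{t3.1}, we may take for $w$ a Frobenius element at $v'$.
\end{proof}

If $\pi$ is the cuspidal representation attached to $\rho$, it follows from this and \cite[Cor.~VII.5]{LL} that $(r,\mathsf{N})$ itself is the Langlands parameter of $\pi_v$.

\subsection{Abelian fibres}

\begin{cor}\label{c5.3} Let $X$ be a smooth connected variety, and let $\sE$ be an irreducible lisse sheaf of rank $2$ on $X$ with determinant $\Lambda(-1)$. For every closed point $x$, there is an abelian variety $B$ over the residue field $\kappa(x)$ such that $\sE_{\bar x}$ is a direct summand of the Galois module $H^1(B_{\bar x},\Lambda)$.
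\end{cor}

\begin{proof} By \cite[Prop.~B.1]{EK} again, some power of $\Fr_x$ is the Frobenius of an irreducible sheaf of rank $2$ on a curve. We may thus apply \cite[Th.~VII.6]{LL} to $\sE(1/2)$. It says that the eigenvalues of $\Fr_x$ on this sheaf are algebraic numbers with all complex absolute values equal to $1$, that they are units at the finite places not dividing $q$, and that their valuations at the other places lie in $[-1/2,1/2]$ if $|\kappa(x)|$ is given valuation $1$. Hence the two eigenvalues of $\Fr_x$ on $\sE_{\bar x}$ are algebraic integers, and are Weil numbers of weight $1$.

By Honda's theorem \cite{honda}, each of them is an eigenvalue of Frobenius on the $H^1$ of an abelian variety over $\kappa(x)$. Let $B$ be the product of these two varieties. Frobenius is semisimple on $H^1(B_{\bar x},\Lambda)$ by Weil, and on $\sE_{\bar x}$ by Theorem \ref{t4.1}, whence the claim.
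\end{proof}

\begin{qns} 1) Is Theorem \ref{t4.1} true for overconvergent $F$-isocrystals of rank $2$? The geometry of \S\ref{s2.C} does not involve $\ell$, but one would need crystalline versions of the theorems of \S\ref{s2.B}.\\
2) Hilbert modular forms of parallel weight $2$ over a field of even degree, with no square integrable component at a finite place, are not known to come from abelian varieties either. Can divisors on the special fibre of a quaternionic Shimura surface be used to prove Frobenius semisimplicity for them?
\end{qns}

\end{document}
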